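\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eorb}{e_{\mathrm{orb}}}
\newcommand{\ve}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Rational homology projective planes]
{A Structure Theorem and a Rationality Criterion for rational homology projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar's problem asks for the classification of projective surfaces with quotient singularities and with the Betti numbers of $\bbP^2$. We show that those with ample canonical class fall into finitely many series: the minimal resolution is obtained from a surface of Picard number at most $250$ by blowing up nodes of a configuration of rational curves, whose dual graph lies in a finite set.

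It follows that such a surface is rational if two of its singular points have at least $250$ exceptional curves each, and that Hwang's cascade conjecture holds up to finitely many types of end surfaces. We also classify, up to finitely many singularity types, the surfaces with four singular points. They form two infinite series, both birational to Enriques surfaces.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{$\bbQ$-homology projective plane} is a normal projective surface $S$ with quotient singularities and with the Betti numbers of $\bbP^2$. J\'anos Koll\'ar met these surfaces as orbit spaces of circle actions on $5$-manifolds. He conjectured that $S$ is rational if its smooth part $S^0$ is simply connected (\cite{Ko1} Conjecture 42), and he posed the general problem behind this conjecture \cite{Ko2}:

\begin{problem}\label{prob}
Classify the $\bbQ$-homology projective planes.
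\end{problem}

The surfaces with $-K_S$ ample have been classified (\cite{KeM}, \cite{La}), and those with $K_S\equiv 0$ have finitely many singularity types. For $K_S$ ample, several infinite series of examples are known (\cite{Ko2}, \cite{HK2}, \cite{AL}). Each is made by repeatedly blowing up the nodes of a fixed configuration of curves. We prove that finitely many types of configuration account for all such surfaces.

Let $f:S'\to S$ be the minimal resolution, $D$ its reduced exceptional divisor, and $L$ the number of components of $D$.

\begin{theorem}\label{main}
There is a finite set $\mathcal G$ of weighted graphs with the following property. Let $S$ be a $\bbQ$-homology projective plane with $K_S$ ample. Then there is a birational morphism $h:S'\to X$ onto a smooth surface such that
\begin{itemize}
\item[(1)] the Picard number $\rho(X)$ is at most $250$,
\item[(2)] $B=h_*D$ is a normal crossing divisor whose dual graph belongs to $\mathcal G$,
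\item[(3)] $h$ is a composition of blow-ups at nodes of $B$ and of its successive reduced total transforms.
\end{itemize}
In particular, if $L\ge 250$, then $S'$ contains a $(-1)$-curve $E$ with $E\cdot D=2$.
\end{theorem}

J. Keum \cite{Ke} proved that $S$ is rational if $H_1(S^0,\mathbb Z)=0$ and every singular point has at most three exceptional curves. Theorem \ref{main} gives a criterion at the other extreme, with no hypothesis on $S^0$.

\begin{theorem}\label{rat}
Let $S$ be a $\bbQ$-homology projective plane which is not rational.
\begin{itemize}
\item[(1)] With at most one exception, the singular points of $S$ belong to a fixed finite list and have in total fewer than $250$ exceptional curves.
\item[(2)] If $\kappa(S')=1$, then the number and the multiplicities of the multiple fibres of $S'$ are bounded by an absolute constant.
\end{itemize}
In particular, a $\bbQ$-homology projective plane is rational if two of its singular points have at least $250$ exceptional curves each.
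\end{theorem}

A \emph{cascade} is a sequence of blow-downs $S'=S'_k\to\dots\to S'_0$ in which every $S'_i$ is the minimal resolution of a $\bbQ$-homology projective plane $S_i$. D. Hwang \cite{Hw} conjectured that every rational $S$ with $K_S$ ample has a cascade with $-K_{S_0}$ ample.

\begin{corollary}\label{casc}
Every $\bbQ$-homology projective plane with ample canonical class has a cascade such that either $-K_{S_0}$ is ample or the singularities of $S_0$ belong to a fixed finite list.
\end{corollary}

If $K_S$ is ample, then $S$ has at most four singular points \cite{HK1}. Recently W. Jo, J. Park and K. Park \cite{JPP} completed the solution of the algebraic Montgomery--Yang problem: there are at most three if $\pi_1(S^0)=\{1\}$. Without this hypothesis four points do occur. Whether a rational surface can have four was raised, for cyclic singularities, in \cite{HK2}. We settle the case of four points, for arbitrary $\pi_1(S^0)$, up to finitely many singularity types. Write $[b_1,\dots,b_k]$ for a chain of smooth rational curves with self-intersections $-b_i$, and $2^{j}$ for $j$ consecutive entries equal to $2$.

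\begin{theorem}\label{four}
Let $S$ be a $\bbQ$-homology projective plane with $K_S$ ample, with four singular points, and with $L\ge 250$. Then $S'$ is a blow-up of an Enriques surface. Three of the singular points are of types $A_1,A_1,A_3$, and the exceptional divisor of the fourth is one of the following:
\begin{itemize}
\item[(I$_m$)] the chain $[2,m+2,2,2,3,2^{m-1}]$;
\item[(II$_m$)] the fork with a central $(-m-2)$-curve and arms $[2]$, $[2]$, $[2,2,3,2^{m-2},3]$, read from the centre.
\end{itemize}
Both types occur for every $m\ge 2$.
\end{theorem}

By Theorem \ref{main}, only finitely many singularity types have $L<250$. Hence the rational surfaces with $K_S$ ample and four singular points have finitely many singularity types.

We do not list the set $\mathcal G$, and we do not decide Koll\'ar's rationality conjecture.

The proof of Theorem \ref{main} runs the minimal model program for $K_{S'}+\frac56D$ and compares the outcome with the Bogomolov--Miyaoka--Yau inequality. The idea of lowering the coefficients of a boundary goes back to Koll\'ar \cite{Ko3} and V. Alexeev \cite{Al}. Their circle of ideas gives birational boundedness for pairs of bounded volume (see \cite{HMX}), which is the closest earlier general result; we do not use it. K. Palka \cite{Pa2} has studied such minimal model programs systematically. Series obtained by blowing up nodes appear in the work of T. tom Dieck and T. Petrie on affine surfaces \cite{tDP}. Curves with $E\cdot D=2$ were used against four singular points, when $H_1(S^0,\mathbb Z)=0$, in \cite{HK3} and \cite{Hw}. From those papers we take the device of applying the main theorem of \cite{HK1} to a modified surface.

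All varieties are defined over $\bbC$.

\section{Preliminaries}

We use the terminology of \cite{KM} for singularities of pairs. Let $S$ be a $\bbQ$-homology projective plane. Then $q(S')=p_g(S')=0$, so $K_X^2=10-\rho(X)$ for every smooth projective surface $X$ birational to $S$. Also $\rho(S')=L+1$, and any two curves on $S$ meet. We write
$$f^*K_S=K_{S'}+\Delta,$$
where $\Delta$ is supported on $D$ and has coefficients in $[0,1)$.

For $p\in\Sing(S)$, let $G_p$ be the local fundamental group and $D_p=f^{-1}(p)$. The components of $D_p$ are smooth rational curves of self-intersection $\le -2$, and there are fewer than $|G_p|$ of them. They form either a \emph{chain}, whose determinant is $|G_p|$, or a \emph{fork}, whose three arms have determinants $r_i$ with $\sum 1/r_i>1$. Conversely, such configurations can be contracted to quotient singularities of a projective surface. A fork is \emph{dihedral} if two arms, called the short arms, are single $(-2)$-curves. A fork is dihedral if it has an arm of determinant $\ge6$, in particular if it has more than $8$ components.

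\begin{definition}
Let $B$ be a reduced curve with rational components on a smooth projective surface $X$. It is \emph{normal crossing} if its singular points are nodes. The \emph{valence} $\beta(C)$ of a component $C$ is the number of branches of $C$ at nodes of $B$, so that
$$(K_X+B)\cdot C=\beta(C)-2.$$
A \emph{tip} is a component of valence $1$. A morphism $h:X'\to X$ as in Theorem \ref{main}(3) is called \emph{toroidal}. It preserves valences, and $K_{X'}+B'=h^*(K_X+B)$ for the reduced total transform $B'$.
\end{definition}

We recall five known results. For an open set $U\subset S$ put
$$\eorb(U)=e(U)-\sum_{p\in\Sing(U)}\Big(1-\frac1{|G_p|}\Big).$$
The volume of a big divisor is the self-intersection of the positive part of its Zariski decomposition.

\begin{theorem}[\cite{Miy}, \cite{KNS}; see \cite{Pa1} 2.5]\label{bmy}
Assume that $K_S$ is ample. Let $\Gamma\subset S$ be a reduced curve, possibly empty, such that $B'=D\cup f^{-1}(\Gamma)$ is normal crossing. Then
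$$0<K_S^2\le\vol(K_{S'}+B')\le 3\,\eorb(S\setminus\Gamma).$$
\end{theorem}

\begin{theorem}[\cite{HK1}, \cite{Be}]\label{five}
A $\bbQ$-homology projective plane with more than four singular points has singularities $3A_1+2A_3$, and its minimal resolution is an Enriques surface.
\end{theorem}

\begin{theorem}[\cite{GPS}]\label{gps}
An affine surface with quotient singularities and with the rational homology of a point is rational.
\end{theorem}

\begin{theorem}[\cite{LS} Theorem 1.1]\label{gap}
Let $(Y,cC)$ be a projective klt surface pair, where $C\neq0$ is an effective Weil divisor. If $K_Y+cC\equiv0$, then $c\le\frac{12}{13}$.
\end{theorem}

The last result is the classification of extremal rational elliptic surfaces, applied to the Jacobian fibration.

\begin{theorem}[\cite{MP}]\label{mp}
Consider an elliptic fibration on a smooth projective surface with $q=p_g=0$. Assume that the fibre components span a hyperplane in $H^2(-,\bbQ)$, and that some fibre is of type $I_k$ with $k\ge1$. Then the singular fibres of the relatively minimal model, multiplicities being ignored, form one of the following lists:
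\begin{gather*}
(II^*,I_1,I_1),\quad (III^*,I_2,I_1),\quad (IV^*,I_3,I_1),\\
(I_4^*,I_1,I_1),\quad (I_2^*,I_2,I_2),\quad (I_1^*,I_4,I_1),\\
(I_9,I_1,I_1,I_1),\quad (I_8,I_2,I_1,I_1),\quad (I_6,I_3,I_2,I_1),\\
(I_5,I_5,I_1,I_1),\quad (I_4,I_4,I_2,I_2),\quad (I_3,I_3,I_3,I_3).
\end{gather*}
\end{theorem}

We also need two local facts. The first is part of the classification of log canonical surface pairs (\cite{KM} Theorems 4.7 and 4.15).

\begin{lemma}\label{lc}
Let $y\in Y$ be a smooth point or a quotient singularity. Let $C$ be a reduced curve germ, possibly empty, such that $(Y,C)$ is log canonical. On the minimal resolution, the exceptional curves and the proper transform of $C$ form a normal crossing divisor. Moreover:
\begin{itemize}
\item[(1)] Every exceptional curve has valence $\le3$. At most one has valence $3$, and if there is one, then at least two exceptional curves are tips.
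\item[(2)] $C$ has at most two branches. If it has two, then the exceptional curves, if any, form a chain joining them.
\end{itemize}
\end{lemma}

The second is well known, and it explains the coefficient $\frac56$.

\begin{lemma}\label{56}
Let $C$ be a reduced curve on a normal surface $Y$. If $(Y,\frac56C)$ is klt, then $(Y,C)$ is log canonical.
\end{lemma}

\begin{proof}
Otherwise the log canonical threshold $u$ of $C$ at some point lies in $(\frac56,1)$. Extract a single exceptional curve $F\cong\bbP^1$ of discrepancy $-1$ for $(Y,uC)$. Adjunction on $F$ gives
$$2=\sum_{x\in F}\Big(1-\frac{1-l_xu}{m_x}\Big).$$
Here $m_x\in\{1,2,\dots,\infty\}$ and each term is at most $1$. The integer $l_x\ge 0$ is positive exactly at the points of the proper transform of $C$, and at these points $m_x<\infty$. Thus $l_x\le1$, and the terms with $l_x=1$ lie in $(\frac56,1)$. There are one or two such terms, so the sum of the remaining terms lies in $(1,\frac76)$ or in $(0,\frac13)$. Neither interval contains a sum of numbers of the form $1-\frac1m$.
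\end{proof}

\section{Proof of Main Theorem}

In this section $K_S$ is ample and $n=|\Sing(S)|$. We may assume $n\ge1$, and $n\le4$ by Theorem \ref{five}. We run the minimal model program for the klt pair $(S',\frac56D)$. The first lemma applies at every stage of the program.

\begin{lemma}\label{tor}
Let $g:S'\to Y$ be a composition of steps of the program, and put $D_Y=g_*D$. Let $\pi:X\to Y$ be the minimal resolution, write $g=\pi\circ h$, and put $B=h_*D$. Then
\begin{itemize}
\item[(1)] $(Y,D_Y)$ is log canonical, and $B$ is a normal crossing divisor containing all $\pi$-exceptional curves;
\item[(2)] $h$ is toroidal, and $E\cdot D=2$ for every $h$-exceptional $(-1)$-curve $E$.
\end{itemize}
\end{lemma}

\begin{proof}
The pair $(Y,\frac56D_Y)$ is klt, so $(Y,D_Y)$ is log canonical by Lemma \ref{56}. Define $\Theta(u)$ by
$$K_X+\Theta(u)=\pi^*(K_Y+uD_Y).$$
Since $\pi$ is minimal, $\Theta(u)\ge0$ for $u\ge0$. The divisor $K_{S'}+\frac56D-g^*(K_Y+\frac56D_Y)$ is effective and contains every $g$-exceptional curve. Pushing it forward to $X$, we get
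\begin{equation}\label{le56}
\Theta(\tfrac56)\le\tfrac56B,
\end{equation}
with strict inequality along each $\pi$-exceptional curve. Hence these curves lie in $B$, and $B$ is normal crossing by Lemma \ref{lc}.

Let $E$ be an $h$-exceptional $(-1)$-curve. It is not a component of $D$, so $f^*K_S\cdot E>0$. Write
$$h^*(K_X+h_*\Delta)=K_{S'}+\Delta+R=f^*K_S+R.$$
Then $R$ is $h$-exceptional and $-R$ is $h$-nef, so $R\ge0$. Since $R\cdot E<0$, the curve $E$ appears in $R$. Thus $E$ has negative discrepancy for $(X,h_*\Delta)$, and hence for $(X,B)$. The latter discrepancy is an integer, so it is $-1$. This means that $E$ is extracted by blowing up nodes only. Every blow-up in $h$ is needed to extract some $(-1)$-curve of $S'$, so $h$ is toroidal.

Finally, $E\cdot D\le2$ because $E$ has valence $2$ in the total transform of $B$, and $E\cdot D\ge E\cdot\Delta>1$.
\end{proof}

From now on, $Y$ is the end of the program.

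\begin{lemma}\label{end}
One of the following cases occurs.
\begin{itemize}
\item[(1)] $K_Y+cD_Y$ is nef for $c=\frac56$.
\item[(2)] $K_Y+cD_Y\equiv0$ for some $c$ with $\frac56<c\le\frac{12}{13}$.
\end{itemize}
\end{lemma}

\begin{proof}
If (1) fails, then $Y$ is a Mori fibre space. Note that $K_Y+D_Y$ is big, since $K_{S'}+D\ge f^*K_S$. If the base were a curve, a general fibre $F$ would satisfy $\frac56D_Y\cdot F<2$. Then $(K_Y+D_Y)\cdot F\le0$, a contradiction. So $\rho(Y)=1$, and $K_Y+cD_Y\equiv0$ for some $c\in(\frac56,1)$. The pair $(Y,cD_Y)$ is klt by Lemma \ref{tor}(1), and Theorem \ref{gap} applies.
\end{proof}

Fix $c$ as in Lemma \ref{end}, and set
$$\ve=1-c,\qquad \Theta=\Theta(c)=\sum\theta_jB_j,\qquad P=K_X+\Theta,$$
where the $B_j$ are the components of $B$. The divisor $P$ is nef. Since $\Theta(u)$ is affine in $u$ and $\Theta(1)\le B$, \eqref{le56} gives $0\le\theta_j\le c$. Put
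$$k_j=K_X\cdot B_j,\qquad w_j=(K_X+B)\cdot B_j=\beta(B_j)-2,\qquad t=\sum_j\max(0,-w_j).$$
If $B_j$ is not $\pi$-exceptional, then $\theta_j=c$. If it is, then $P\cdot B_j=0$ and $k_j\ge0$. The valence of $B_j$ is at least that of its proper transform in $D$, so
\begin{equation}\label{t}
t\le3n\le12.
\end{equation}

Let $K_X+B=M+N$ be the Zariski decomposition, with positive part $M$. The key estimate is the following.

\begin{lemma}\label{PB}
We have $P\cdot B\le M^2/\ve+t$ and $M\cdot B\le M^2/\ve$.
\end{lemma}

\begin{proof}
The divisor $B-\Theta(1)$ is effective and $\pi$-exceptional, so $M$ is the pull-back of the positive part of $K_Y+D_Y$. In particular $M\le K_X+\Theta(1)$, and $M$ is orthogonal to the $\pi$-exceptional curves. Since $P$ is nef and $P\le K_X+B$, we also have $P\le M$. Write $M-P=\Xi=\sum\xi_jB_j$. Then
$$0\le\Xi\le\Theta(1)-\Theta(c)=\ve\,\pi^*D_Y\le\ve\,\Theta(1)\le\ve B .$$
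Now $B-\Theta=\Xi+N$ and $M\cdot N=0$. Therefore
\begin{align*}
\ve\,P\cdot B=P\cdot(B-\Theta)&=P\cdot\Xi-\Xi\cdot N\\
&=(P+M)\cdot\Xi-\Xi\cdot(K_X+B)\\
&=M^2-P^2-\sum\xi_jw_j\ \le\ M^2+\ve t .
\end{align*}
Similarly, $\ve\,M\cdot B=M\cdot(B-\Theta)=M^2-M\cdot P\le M^2$.
\end{proof}

\begin{lemma}\label{K2}
We have
\begin{align}
\sum(1-\theta_j)k_j&\le P\cdot B+ct,\label{sumk}\\
-K_X^2&\le\frac c\ve\,(P\cdot B+ct)+c\,P\cdot B.\label{KX}
\end{align}
\end{lemma}

\begin{proof}
Since $B\cdot B_j=w_j-k_j$, we have
$$P\cdot B=\sum(1-\theta_j)k_j+\sum\theta_jw_j,$$
which gives \eqref{sumk}. For every $j$ we have $\theta_jk_j\le\frac c\ve(1-\theta_j)k_j$, because either $\theta_j=c$, or $\theta_j<c$ and $k_j\ge0$. Also $P\cdot\Theta=c\,P\cdot B$. Now \eqref{KX} follows from
$$-K_X^2=K_X\cdot\Theta-K_X\cdot P=\sum\theta_jk_j+P\cdot\Theta-P^2. \qedhere$$
\end{proof}

Let $B'$ be the reduced total transform of $B$ on $S'$. Following \cite{AL}, we call the components of $B'-D$ \emph{survivors}. They are $h$-exceptional, so each of them is a smooth rational curve meeting the rest of $B'$ in exactly two points.

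\begin{lemma}\label{rho}
We have $M^2\le9$ and $\rho(X)\le250$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset S$ be the image of the survivors. By Theorem \ref{bmy},
$$M^2=\vol(K_{S'}+B')\le3\,\eorb(S\setminus\Gamma).$$
The set $\Gamma\cup\Sing(S)$ is a disjoint union of copies of $\bbC^*$ and of at least $n$ points, so its complement has Euler number at most $3-n$. If $h$ is not an isomorphism, then $\Gamma$ contains a singular point by Lemma \ref{tor}(2). Thus
$$\eorb(S\setminus\Gamma)\le3-n+\frac{n-1}2+\eta=\frac{5-n}2+\eta,$$
where $\eta=1/\max|G_p|$ if $h$ is an isomorphism, and $\eta=0$ otherwise. In particular $M^2\le9$.

In case (2) of Lemma \ref{end} we have $P\equiv0$. Then \eqref{t} and \eqref{KX} give $-K_X^2\le12c^2/\ve<133$, so $\rho(X)\le142$.

In case (1), Lemmas \ref{PB} and \ref{K2} give $-K_X^2\le35M^2+10t$. Hence
$$\rho(X)\le10+105\Big(\frac{5-n}2+\eta\Big)+30n=250-\frac{45}2(n-1)+105\,\eta .$$
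Suppose $\rho(X)\ge251$. Then $L\ge250$, so $\eta<n/250$, and the right hand side is less than $251$. This is a contradiction.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Assertions (1) and (3) are Lemmas \ref{rho} and \ref{tor}. If $L\ge250$, then $h$ is not an isomorphism, and Lemma \ref{tor}(2) gives the last assertion. It remains to bound the dual graph of $B$. Below, ``bounded'' means bounded by an absolute constant. Since $\frac1{13}\le\ve\le\frac16$, the numbers $P\cdot B$ and $M\cdot B$ are bounded by Lemma \ref{PB}.

If $B_j$ is not $\pi$-exceptional, then
$$0\le P\cdot B_j\le(K_X+cB)\cdot B_j=\ve k_j+cw_j.$$
Hence, for every $j$,
\begin{equation}\label{klow}
k_j\ge-12\max(0,w_j).
\end{equation}

\medskip\noindent
Step 1. \emph{The sum $\sum|w_j|$ is bounded.}

Write $N=\sum\nu_jB_j$. Then $0\le\nu_j\le1-\theta_j$, and
$$M\cdot B=\sum_j\big(\nu_jk_j+(1-\nu_j)w_j\big).$$
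If $B_j$ is $\pi$-exceptional or $w_j\le0$, then $k_j\ge0$, and the $j$-th term is at least $\min(0,w_j)$. For the other components we have $w_j\ge1$ and $\nu_j\le\frac16$. Moreover $k_j\ge-1$ whenever $\nu_j>0$, since then $B_j^2<0$. So for these components the $j$-th term is at least $\frac23w_j$, and the sum of their $w_j$ is at most $\frac32(M\cdot B+t)$. By Lemma \ref{lc}(1), the positive $w_j$ of the $\pi$-exceptional curves add up to at most $t/2$.

\medskip\noindent
Step 2. \emph{The number of components of $B$ is bounded.}

The divisor $B$ has at most $4$ connected components. By Step 1, the curves with $w_j=0$ form a bounded number of disjoint chains and cycles. Delete one curve from each cycle. By \eqref{klow}, what remains is a union of chains of smooth rational curves of self-intersection $\le-2$. It is negative definite, so it has fewer than $\rho(X)$ components.

\medskip\noindent
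Step 3. \emph{The self-intersections are bounded.}

The $k_j$ are bounded below by \eqref{klow}. Since $\frac1{13}\le1-\theta_j\le1$, they are bounded above by \eqref{sumk} and Step 2. The number of nodes of $B$ is bounded by Steps 1 and 2, so the adjunction formula bounds every $|B_j^2|$.

Thus only finitely many weighted graphs occur. \qed

\section{Rationality and Cascades}

\noindent{\bf Proof of Theorem \ref{rat}.}
Since $S'$ is not rational and $q(S')=0$, the divisor $K_{S'}$ is pseudo-effective. So either $K_S$ is ample, or $K_S\equiv0$ and $\Delta=0$. In the second case $S'$ is an Enriques surface and $D$ consists of nine $(-2)$-curves. Assume therefore that $K_S$ is ample, and keep the notation of Section 3.

(1) Let $E$ be a survivor. Suppose that its two intersection points with $B'-E$ do not lie on one and the same $D_p$. Then $f(E)$ is homeomorphic to $\bbP^1$, and $H^i(S,\bbQ)\to H^i(f(E),\bbQ)$ is an isomorphism for $i\le3$. Since $S$ is a rational homology manifold, duality shows that the affine surface $S\setminus f(E)$ has the rational homology of a point. This contradicts Theorem \ref{gps}.

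Hence every survivor meets a single $D_p$ twice, and distinct survivors are disjoint. Their images on $S$ must meet, so the point $p$ is the same for all of them. Each connected component of the exceptional locus of $h$ lies in $B'$ and contains a survivor. Thus $h$ is an isomorphism near $D-D_p$, and the assertion follows from Theorem \ref{main}(1) and (2). If there are no survivors, then $h$ is an isomorphism and no point need be excepted.

(2) Let $F$ be a general fibre of the elliptic fibration of $X$, and let $m_i$ be the multiplicities. By the canonical bundle formula, $K_X\equiv\lambda F+R$, where $R$ is effective and vertical, and
$$\lambda=-1+\sum\Big(1-\frac1{m_i}\Big)\ge\frac16 .$$
Since $K_X+B$ is big, some $B_j$ is horizontal. Then $\lambda\,F\cdot B_j\le k_j$, and $k_j$ is bounded. Each $m_i$ divides $F\cdot B_j$, so $\lambda$ and all $m_i$ are bounded. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{casc}.}
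Assume that $L$ exceeds a large absolute constant. We claim that some $h$-exceptional $(-1)$-curve $E$ meets a component $W$ of $D$ with $W^2\le-3$.

If both neighbours of some such $E$ are $h$-exceptional, the claim follows from negative definiteness. Otherwise every $h$-exceptional $(-1)$-curve meets the proper transform of $B$, and there are at most two of them over each node of $B$. As $\rho(X)$ and the number of nodes are bounded, the extraction of one of them, say $E$, takes a large number of blow-ups. All of these are centred on the proper transforms of a component of $B$ which $E$ meets. The self-intersections in $B$ are bounded, so the claim follows.

Let $U$ be the other component of $D$ meeting $E$, and contract $E$. The image of $D-U$ consists of $L-1$ curves of self-intersection $\le-2$. They form chains and forks, and the determinants of the arms have not increased. Contracting them gives a $\bbQ$-homology projective plane.

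We repeat this as long as the canonical class is ample and $L$ is large. If the process stops with $K_{S_0}$ ample, then the singularities of $S_0$ lie in a finite list by Theorem \ref{main}. Suppose it stops with $K_{S_0}\equiv0$, and let $D_0$, $\Delta_0$ be the divisors $D$, $\Delta$ of $S_0$. By Theorem \ref{gap}, applied to the extraction of a single curve, the coefficients of $\Delta_0$ are at most $c=\frac{12}{13}$. The proof of Lemma \ref{K2} then applies to $(X,B,\Theta)=(S_0',D_0,\Delta_0)$ with $P\equiv0$. It bounds the number of components of $D_0$ and their self-intersections. \qed

\section{Four Singular Points}

In this section we prove Theorem \ref{four}, apart from the existence statement, which is Example \ref{ex}. Assume that $K_S$ is ample, $n=4$ and $L\ge250$.

We run the program of Section 3 first over $S$. This gives $g_1:S'\to Y_1$, which contracts only components of $D$. Write
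$$K_{S'}+\Theta_1=g_1^*(K_{Y_1}+\tfrac56D_{Y_1}).$$
This divisor is $f$-nef, so $0\le\Theta_1\le\Delta$. By Lemma \ref{rho} the program does not end at $Y_1$. Its next step $Y_1\to Y_2$ contracts the image of a curve $E\not\subset D$ to a point $y$. By Lemma \ref{tor} applied to $Y_2$, the curve $E$ is a $(-1)$-curve with $E\cdot D=2$, and $D+E$ is normal crossing. Since the step is negative,
\begin{equation}\label{neg}
\Theta_1\cdot E<1 .
\end{equation}
Note that the components of $D+E$ form a basis of $H^2(S',\bbQ)$.

If $f(E)$ passed through two singular points, we would have $\eorb(S\setminus f(E))\le0$, contrary to Theorem \ref{bmy}. So $E$ meets a single $D_{p_0}$ twice, and $D_{p_0}+E$ contains a unique cycle $C$. We call the other singular points $p_1,p_2,p_3$ \emph{interior}. Since $e(f(E))=1$, Theorem \ref{bmy} gives
\begin{equation}\label{plat}
\frac1{|G_{p_1}|}+\frac1{|G_{p_2}|}+\frac1{|G_{p_3}|}>1 .
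\end{equation}

\begin{lemma}\label{shape}
The divisor $T=D_{p_0}+E-C$ is non-zero and meets only one component $C_0$ of $C$. The chain $C-C_0$ is negative definite. Moreover, one of the following cases occurs.
\begin{itemize}
\item[(1)] $T$ is a chain, meeting $C_0$ at one of its ends.
\item[(2)] $D_{p_0}$ is a dihedral fork, $C_0$ lies on its long arm, and $T$ is the connected component of $D_{p_0}-C_0$ containing the centre.
\item[(3)] $T$ consists of two disjoint $(-2)$-curves.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Phi\subset S'$ be the preimage of $y$. It is a tree containing $E$, so $C\not\subset\Phi$, and the image of $C$ has at least two branches at $y$. By Lemmas \ref{lc}(2) and \ref{tor}, $\Phi$ is a chain contained in $C$, and all its components have valence $2$ in $D+E$.

Let $U$ and $W$ be the components of $D$ meeting $E$. If one of them is not in $\Phi$, its coefficient in $\Theta_1$ is $\frac56$. By \eqref{neg} we may assume $U\subset\Phi$. Then $U$ is a tip of $D_{p_0}$ and $U\ne W$. If $D_{p_0}$ is a chain, or if $W\subset\Phi$, it follows that $T=0$ or that (1) holds.

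Assume that $D_{p_0}$ is a fork and $W\not\subset\Phi$. By \eqref{neg}, the coefficient of $U$ in $\Theta_1$ is less than $\frac16$. The chain $\Phi-E$ is part of an arm; let $r$ be its determinant. The divisor $K_{S'}+\Theta_1$ is numerically trivial on this chain, and the end opposite to $U$ meets a curve with coefficient $\frac56$. So the coefficient of $U$ is at least $\frac5{6r}$, and $r\ge6$. Thus the fork is dihedral and $U$ is the tip of its long arm. On the short arms $\Delta$ has coefficients less than $\frac12$, so $W$ is not a short arm. If $W$ lies on the long arm we get (2), and if $W$ is the centre we get (3).

Since $q=p_g=0$, the restriction $H^0(K_{S'}+C)\to H^0(\omega_C)\cong\bbC$ is an isomorphism. Hence
\begin{equation}\label{Z}
K_{S'}+C\sim Z\ge0,\qquad Z\cap C=\emptyset .
\end{equation}
Therefore the negative part of $K_{S'}+D+E$ contains no component of $C$. Its positive part $M'$ thus satisfies $0\le M'\cdot C_i\le\beta(C_i)-2$ for each component $C_i$ of $C$. As $M'^2>0$, the components of $C$ of valence $2$ form a negative definite divisor. Since $D+E$ is not negative definite, $T\ne0$.
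\end{proof}

Contract $(-1)$-curves in the chain $C-C_0$ as long as there are any. This gives a toroidal morphism $S'\to X_1$, and we keep the same names for the images of curves. On $X_1$ the chain $C-C_0$ is either empty or consists of curves of self-intersection $\le-2$. Contracting $C-C_0$, $T$ and the three interior $D_{p_i}$, we get a $\bbQ$-homology projective plane $\bar S$ with minimal resolution $X_1$. It has at least four singular points.

\begin{lemma}\label{notfour}
The surface $\bar S$ has more than four singular points.
\end{lemma}

\begin{proof}
Suppose it has four. Then $T$ is connected, and $C=C_0$ is an irreducible nodal curve on $X_1$.

\medskip\noindent
Step 1. \emph{An elliptic fibration.}

Let $R$ be the divisor with coefficient $1$ on each component of $T$, except for coefficient $\frac12$ on the two short arms in case (2) of Lemma \ref{shape}. Then $C+R$ has non-positive degree on every component of $T$. So the pull-back of the image $\bar C\subset\bar S$ of $C$ is at most $C+R$. This gives $0<\bar C^2\le C^2+1$, and hence $C^2\ge0$.

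Blow up the point $C\cap T$, and then successively the points over it on the proper transforms of $C$, until $C^2=0$. Call the resulting surface $X_2$. Let $T^+$ be the reduced total transform of $T$, and let $A$ be its component meeting $C$. Then $A\cong\bbP^1$ and $A\cdot C=1$. Put
$$V=(T^+-A)+D_{p_1}+D_{p_2}+D_{p_3}.$$
By Lemma \ref{shape}, each connected component of $V$ is the exceptional divisor of a quotient singularity. Also $T^+-A$ meets $A$ in at most one point, unless it consists of two disjoint $(-2)$-curves. The components of $C+A+V$ form a basis of $H^2(X_2,\bbQ)$. Since all our modifications were toroidal, $K_{X_2}+C+A+V$ is big.

As in \eqref{Z}, $K_{X_2}+C\sim Z\ge0$ with $Z\cap C=\emptyset$. Since $A+V$ is negative definite, $Z$ is not supported on $V$. Let $Z^*$ be the projection of $Z$ orthogonal to the components of $V$. It is a non-zero effective $\bbQ$-divisor disjoint from $C$. The space $C^\perp$ is spanned by $C$ and the components of $V$, so $Z^*$ is $\bbQ$-linearly equivalent to a positive multiple of $C$. As $K_{X_2}\cdot C=0$, we obtain an elliptic fibration $X_2\to\bbP^1$ with a fibre $dC$, for some $d\ge1$.

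The components of $C+V$ are vertical and form a basis of $C^\perp$. So Theorem \ref{mp} applies, and every fibre $F\ne dC$ has exactly one component $\Gamma_F$ outside $V$. No other component of $F$ can be a $(-1)$-curve. Call $F$ \emph{minimal} if it contains no $(-1)$-curve.

Some fibre $F_0\ne dC$ is multiple or non-minimal. For otherwise the canonical bundle formula would give $K_{X_2}\sim-C$, that is, $Z=0$.

\medskip\noindent
Step 2. \emph{The fibres $F\ne dC$.}

(a) Let $F$ be of type $I_0$. Then $\Gamma_F$ is an elliptic curve. So $F$ is minimal and contains no component of $V$.

(b) Let $F$ be of type $I_k$, $k\ge1$. Since $V$ contains no cycle, $\Gamma_F$ lies on the cycle of $F$. Hence $F$ is obtained from its minimal model by blowing up nodes only, and $F_{\rm red}-\Gamma_F$ is a chain, possibly empty. Its determinant is $k\mu^2$, where $\mu$ is the multiplicity of $\Gamma_F$ in the pull-back of the reduced minimal fibre. Indeed, the principal cofactors of the intersection matrix of $F$ are proportional to the squares of the multiplicities, and the ratio does not change under blowing up. If $F$ is not minimal, then $\mu\ge2$. Thus $F$ carries at most one interior point. Its order is at least $k$, and at least $4$ if $k=1$.

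(c) Let $F$ be of one of the starred types in Theorem \ref{mp}. If $F$ is minimal, then $F_{\rm red}-\Gamma_F$ has at most three connected components, and if it has more than one, then $\Gamma_F$ has multiplicity $\ge2$.

Suppose that $F$ is not minimal, so that $\Gamma_F$ is a $(-1)$-curve. The graph of a quotient singularity contains no subdivided affine Dynkin diagram. So $\Gamma_F$ separates two components of the minimal fibre, and $F_{\rm red}-\Gamma_F$ has exactly two connected components. Each of them contains a curve of self-intersection $\le-3$. One of them has at least three curves, because the minimal fibre has at least six. The corresponding local groups have orders at least $3$ and $7$.

\medskip\noindent
Step 3. \emph{The contradiction.}

The fibre $dC$ is of type $I_1$. Suppose that no fibre is starred. By (a), (b) and Theorem \ref{mp}, the orders of the interior points are then at least
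$$(9,4,4),\quad(8,2,4),\quad(6,3,2)\quad\text{or}\quad(5,5,4),$$
contrary to \eqref{plat}.

So, besides $dC$ and fibres of type $I_0$, there are just one starred fibre $F_1$ and one fibre of type $I_k$. The fibre $F_1$ carries at least two interior points. It is minimal by (c) and \eqref{plat}, since $\frac12+\frac13+\frac17<1$. A starred fibre is never multiple, so $F_1\ne F_0$. By (a)--(c), both $\Gamma_{F_0}$ and $\Gamma_{F_1}$ have multiplicity at least $2$ in their fibres.

The map $A\to\bbP^1$ has degree $d$ and is totally ramified at $A\cap C$. By the Hurwitz formula, $A$ meets $F_0\cup F_1$ in at least $d+1$ points. Since $A\cdot(F_0+F_1)=2d$, the local intersection number is $1$ at two or more of these points. Such points lie on $T^+-A$. Hence $T^+-A$ consists of two disjoint $(-2)$-curves, each of multiplicity $1$ in $F_0$ or $F_1$.

By (c), $F_1$ contains at most one of these two curves. But $F_0$ contains neither: it is multiple, or else $(F_0)_{\rm red}-\Gamma_{F_0}$ is a chain of determinant at least $4$. This is a contradiction.
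\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{four}.}
By Lemma \ref{notfour} and Theorem \ref{five}, $X_1$ is an Enriques surface and $\bar S$ has singularities $3A_1+2A_3$. By \eqref{plat}, at least two interior points are of type $A_1$. This excludes case (3) of Lemma \ref{shape}. So $T$ is connected, and $C-C_0$ is of type $A_1$ or $A_3$.

Thus $C$ is a cycle of two or four $(-2)$-curves, and it supports a fibre of an elliptic fibration of $X_1$ (\cite{BHPV} VIII.17). Let $A$ be the component of $T$ meeting $C$, and put $V=(T-A)+\sum_{i=1}^3D_{p_i}$. As before, Theorem \ref{mp} applies, and $V$ is obtained by deleting one component from each of the other fibres. All connected components of $V$ are chains. Going through the lists of Theorem \ref{mp} which contain $I_2$ or $I_4$, we see that $V$ has at most three connected components. Hence $T=A$ is of type $A_1$. It follows that the interior points are of types $A_1,A_1,A_3$, and that $C$ has four components on $X_1$.

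The toroidal morphism $S'\to X_1$ has only one exceptional $(-1)$-curve, namely $E$. So it starts by blowing up a node of $C$, and each further centre lies on the last exceptional curve.

\medskip\noindent
Case 1. $E$ meets $C_0$.

Then all centres lie on $C_0$. If there are $m$ of them, $D_{p_0}$ is the chain (I$_m$).

\medskip\noindent
Case 2. $E$ does not meet $C_0$.

Then $D_{p_0}$ is a fork with centre $C_0$. It has $L-5>8$ components, so it is dihedral. One short arm is $T$, and the other is a $(-2)$-curve $E'$ meeting $C_0$ and $E$. Of the two neighbours of $E$, only the exceptional curve of the penultimate blow-up has self-intersection $-2$. So $E'$ is extracted as in Case 1, say by $m$ blow-ups, and $E$ comes from blowing up the node of $E'$ not on $C_0$. This gives the fork (II$_m$). \qed

\section{Examples and Further Discussion}

\begin{example}\label{ex}
We construct the two series of Theorem \ref{four}. The Enriques surface is obtained by the usual base change method, as in \cite{Sch}. Consider the elliptic K3 surface
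$$y^2=x(x-1)(x-s^4).$$
It has fibres of type $I_8$ at $s=0,\infty$, and of type $I_2$ at $s^4=1$. The $2$-torsion section $Q=(0,0)$ is disjoint from the zero section. It meets the identity component of each $I_2$, and the component opposite to the identity in each $I_8$. The involution $s\mapsto-s$ preserves every component of the two fibres $I_8$. So its composition with translation by $Q$ is a fixed point free involution.

The quotient is an Enriques surface $X_1$ with two double fibres of type $I_4$ and two fibres of type $I_2$. The image $T$ of the zero section is a $(-2)$-curve which meets exactly one component of each of these four fibres. Let $C$ be one of the two cycles $I_4$, and $C_0$ its component meeting $T$. Then $T\cdot C=1$. In the other three fibres, the components not meeting $T$ form a configuration $A_3+2A_1$.

Blow up a node of $C$ on $C_0$ as in Case 1 or Case 2 above. Then contract $A_3+2A_1$, together with $T$ and all components of the total transform of $C$ except the last $(-1)$-curve $E$. We get a $\bbQ$-homology projective plane $S$ with four singular points, the fourth being of type (I$_m$) or (II$_m$). Since $K_{X_1}\equiv0$, the class $K_S$ is numerically a positive multiple of the image of $E$. Hence it is ample. For (I$_m$), the fourth point has order $8m^2+12m+5$, and
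$$K_S^2=\frac{4m^2}{8m^2+12m+5}.$$
These surfaces also show that the exceptional point in Theorem \ref{rat}(1) must be allowed.
\end{example}

\begin{example}
Koll\'ar's rational surfaces with $K_S$ ample \cite{Ko2} are obtained by toroidal blow-ups from four general lines in $\bbP^2$ (see \cite{HK2}, \cite{AL}). They have two singular points, and both can have arbitrarily many exceptional curves. So the hypothesis of the criterion in Theorem \ref{rat} is satisfied by infinitely many surfaces with $K_S$ ample. Three unbounded points cannot occur when $K_S$ is ample: if the survivors passed through three singular points, we would have $\eorb(S\setminus\Gamma)\le0$ in the proof of Lemma \ref{rho}.
\end{example}

\begin{remark}
Theorem \ref{gap} affects only the constants. With Koll\'ar's earlier bound $\frac{41}{42}$ \cite{Ko3} in place of $\frac{12}{13}$, the same proofs give all our results with $490$ in place of $250$. We do not expect either number to be sharp.
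\end{remark}

\begin{remark}
By Theorem \ref{main} and the proof of Theorem \ref{rat}, a non-rational $\bbQ$-homology projective plane either has singularities in a finite list, or lies in one of finitely many series in which a single singular point grows along cycles of rational curves. To enumerate these series, or to settle the rational surfaces with four singular points and $L<250$, one would need a much smaller bound in Theorem \ref{main}(1).
\end{remark}

\end{document}
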